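\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[equation]{Remark}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\calA}{{\mathcal A}}
\newcommand{\calG}{{\mathcal G}}
\newcommand{\calI}{{\mathcal I}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\Mloc}{{\rm M}^{\rm loc}}
\newcommand{\pf}{{\rm pf}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\br}{\breve}
\newcommand{\wti}{\widetilde}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}

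\begin{document}

\title{Local models are determined by their fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of He, Pappas and Rapoport that a local model of a Shimura variety is determined by its generic and special fibers, together with the action of the parahoric group scheme. The result holds for all reductive groups and all primes. It follows from a mapping property: for a normal projective equivariant model of the flag variety, every equivariant surjection from its special fiber onto the admissible locus lifts to a morphism to the local model.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{} The subject of this paper is the problem of recognizing a local model from its two fibers. Local models are projective schemes over $p$-adic rings of integers which describe the singularities of Shimura varieties with parahoric level. They have been constructed by means of lattice chains \cite{RZ}, of affine Grassmannians for power series rings \cite{PZ}, and of $p$-adic geometry \cite{SW,AGLR}. Their fibers are familiar objects. The generic fiber is a flag variety, and the special fiber is a union of affine Schubert varieties. It is much harder to see how the two are put together. He, Pappas and Rapoport conjectured in \cite{HPR} that, once the parahoric group is taken into account, there is only one way to do this. We prove their conjecture, without any restriction on the group or on the prime.

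\subsection{} To state the result, let $F$ be a finite extension of $\Q_p$ and let $k$ be an algebraic closure of its residue field. Let $G$ be a connected reductive group over $F$, let $\calG$ be a parahoric model of $G$, and let $\{\mu\}$ be a conjugacy class of minuscule cocharacters with reflex field $E$. Write $X=X_\mu$ for the corresponding flag variety over $E$.

A \emph{model} of $X$ over $\calO_E$, or over an extension of $\calO_E$, is a flat proper scheme $N$ with an action of $\calG$ and an equivariant identification of its generic fiber with $X$. Morphisms of models are the identity on $X$. We write $N_k$ for the geometric special fiber and $N_k^\pf$ for its perfection.

The local model $\Mloc=\Mloc_{\calG,\mu}$ is a projective model with reduced special fiber. The perfection of $\Mloc_k$ is the admissible locus $\calA=\calA_{\calG,\mu}$ in the Witt vector affine flag variety (see \S\ref{ssLM}). Conjecture 2.13 of \cite{HPR}, which is made for tamely ramified $G$, asserts that a projective model whose geometric special fiber is equivariantly isomorphic to $\Mloc_k$ is isomorphic to $\Mloc$. We show more.

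\begin{thm}\label{thmA}
Let $N$ be a model of $X$ over $\calO_E$. Suppose that $N_k^\pf$ is equivariantly isomorphic to $\calA$. Then the normalization of $N$ is isomorphic to $\Mloc$. If $N_k$ is also reduced, then $N\simeq\Mloc$. In particular, \cite[Conjecture 2.13]{HPR} is true.
\end{thm}

The closest earlier result is due to Ansch\"utz, Gleason, Louren\c{c}o and Richarz \cite{AGLR}, who prove a variant of the conjecture on their way to the conjecture of Scholze and Weinstein. They recover a weakly normal model from its two fibers \emph{and the specialization map between them}, and they determine this map for local models by using convolution. In Theorem \ref{thmA}, nothing is assumed about the specialization map of $N$, and $N$ need not be embedded in an affine Grassmannian. As far as we know, the conjecture itself had remained open. A characterization of a different kind, by a Tannakian moduli problem, is proposed in \cite{LRVW}.

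\subsection{} We deduce Theorem \ref{thmA} from the following mapping property, which is our main result. Let $\br E$ be the completion of the maximal unramified extension of $E$.

\begin{thm}\label{thmB}
Let $R$ be the ring of integers of a finite extension of $\br E$, and let $N$ be a normal projective model of $X$ over $R$. Then every equivariant surjective morphism
\[
f: N_k^\pf\longrightarrow \calA
\]
is induced by a morphism of models $N\to \Mloc\otimes_{\calO_E}R$.
\end{thm}

Thus one can decide whether $N$ dominates the local model by looking only at $N_k$. This is a special property of local models. Even the uniqueness statement fails for the splitting models of \cite{PR}; see Remark \ref{remEx}.

We also show that the generic fiber need not be prescribed. If $G$ splits over an unramified extension, then $\Mloc$ is the only flat proper equivariant lift of $\Mloc_k$. For any adjoint $G$, each such lift is the local model of a minuscule cocharacter which has the same image as $\mu$ in the inertia coinvariants (Theorem \ref{thmC}).

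\subsection{} Here is an outline of the proof. We take an ample line bundle $L$ on $\Mloc$ and lift a power of $f^*L$ to a line bundle $L'$ on $N$. The weights of a maximal split torus force the extremal torus fixed points of $X$ to have matching reductions in the two models. Taking orbits, we find that each irreducible component of $\Mloc_k$ also appears, birationally, in $N_k$.

For ramified groups, these weights do not determine the restriction of $L'$ to $X$. They only determine certain sums of its degrees. The key point is that, among nef line bundles with the given sums, $L$ is the only one of largest volume. So $L$ and $L'$ agree on $X$, and a negativity argument then produces the morphism.

Several of the tools are classical. The lifting of line bundles uses the $p$-adic logarithm, as in \cite{BO}. The last step is a variant of the theorem of Matsusaka and Mumford \cite{MM} and uses the negativity lemma \cite[Lemma 3.39]{KM}. It can also be viewed as an elementary case of the uniqueness theorem of Yuan and Zhang for the non-archimedean Monge--Amp\`ere equation \cite{YZ}. The use of torus fixed sections and their orbits to study local models goes back to \cite{Zhu,PZ,Ri}. We prove these tools in the form that we need.

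\section{Preliminaries: flag varieties and local models}

\subsection{Notation}\label{ssNot}
Let $C$ be an algebraic closure of $\br F$ which contains $E$, and set $I=\Gal(C/\br F)$. Let $K\subset C$ be a finite extension of $\br E$, with ring of integers $R$ and uniformizer $\pi$. Its residue field is $k$. Set $d=\dim X$.

A model over $R$ is integral, and its special fiber is connected of pure dimension $d$. It is normal if its special fiber is reduced. Since $\calG$ is smooth, the normalization of a model is again a model. We call a line bundle on a projective model \emph{nef} if it is nef on the special fiber. The tensor product of a nef and an ample line bundle is ample on the special fiber, and hence ample \cite[4.7.1]{EGA}. In particular, a nef line bundle is also nef on $X$.

Choose a maximal split torus $S$ of $G_{\br F}$ whose apartment contains the facet of $\calG$. It extends to a split subtorus of $\calG\otimes\calO_{\br F}$, which we also denote by $S$. The group $G_{\br F}$ is quasi-split, so the centralizer $T$ of $S$ is a maximal torus and is contained in a Borel subgroup $B$ defined over $\br F$. Let $W$ be the absolute Weyl group and $W_0=W^I$ the relative one. Denote by $\alpha_j$ the absolute simple roots, by $s_j$ the simple reflections, and by $\varpi_j$ the fundamental weights, taken in the rational span of the roots. These are permuted by $I$. For $\lambda\in X_*(T)$, we write $\bar\lambda$ for its image in $X_*(T)_I$.

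\subsection{Fixed points and weights}\label{ssFix}
Let $\mu\in X_*(T)$ be the dominant member of $\{\mu\}$. The $T$-fixed points of $X(C)$ are the points $x_\lambda$ for $\lambda\in W\mu$. We choose signs so that the tangent weights at $x_\lambda$ are the roots $\alpha$ with $\lan\alpha,\lambda\ran=1$. If $N$ is a model, we write $x_\lambda^N\in N(k)$ for the reduction of $x_\lambda$.

We call $\lambda$ \emph{extremal} if $\lambda=w\mu$ with $w\in W_0$. Then $x_\lambda$ is defined over $\br E$. We set $\nu_\lambda=w(2\rho^\vee)\in X_*(S)$, where $2\rho^\vee$ is the sum of the positive coroots. All tangent weights at $x_\lambda$ are positive on $\nu_\lambda$.

If $L$ is an $S$-linearized line bundle and $z$ is an $S$-fixed point, let $\wt_L(z)\in X^*(S)$ be the character by which $S$ acts on the fiber of $L$ at $z$. On a model, we have $\wt_L(x_\lambda)=\wt_L(x_\lambda^N)$.

Set $J=\{j\ |\ \lan\alpha_j,\mu\ran=1\}$. Since $\mu$ is minuscule, $J$ meets each component of the Dynkin diagram at most once. Hence $X_C=\prod_{j\in J}X_j$, where $X_j$ is a flag variety of Picard number one. Its dimension $d_j$ is the number of positive roots which involve $\alpha_j$. So $d_i=d_j$ whenever $i,j\in J$ lie in the same $I$-orbit.

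Every line bundle on $X_C$ has the form $L=\boxtimes_{j\in J}\calO(a_j)$. It is nef if all $a_j\geq0$, and ample if all $a_j>0$. Its volume is
\begin{equation}\label{eqVol}
(L^d)=c_X\prod_{j\in J}a_j^{d_j},
\end{equation}
for a constant $c_X>0$. Set $\chi=\sum_{j\in J}a_j\varpi_j$. For each $S$-linearization of $L$, there is $c\in X^*(S)_\Q$ such that
\begin{equation}\label{eqWt}
\wt_L(x_{w\mu})=(w\chi)|_S+c\qquad\text{for all } w\in W.
\end{equation}
Indeed, this holds with $c=0$ for the $G_{\rm ad}$-linearization of a power of $L$, and two $S$-linearizations differ by a character.

\subsection{Local models}\label{ssLM}
We recall the following known results.

\begin{thm}\label{thmLM}
The local model $\Mloc$ has these properties.
\begin{itemize}
\item[a)] It is a projective model of $X$ over $\calO_E$, and $\Mloc_k$ is reduced.
\item[b)] The perfection of $\Mloc_k$ is equivariantly identified with the admissible locus $\calA$. This is the union of the closures of the $\calG(k)$-orbits of the translation points $t_{\bar\lambda}$, for $\lambda$ extremal.
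\item[c)] For every $\lambda\in W\mu$, the point $x_\lambda$ reduces to $t_{\bar\lambda}$.
\end{itemize}
\end{thm}

Part (a) is \cite[Theorem 1.2]{AGLR} together with \cite[Corollary 1.4]{GL}. Part (b) is \cite[Theorem 6.16]{AGLR}; see \cite[Theorem C]{Ha} for the fact that the extremal $\lambda$ suffice. Part (c) follows from the functoriality of the Beilinson--Drinfeld Grassmannian for $T\subset G$. The point $x_\lambda$ comes from the Grassmannian of $T$, and for a torus the specialization map is the projection $X_*(T)\to X_*(T)_I$; see \cite[\S 21.3]{SW} and \cite[\S 4]{AGLR}. For tamely ramified $G$, the scheme $\Mloc$ is the local model of \cite{HPR}, which is the model of \cite{PZ} for a $z$-extension of $G$; see \cite[\S 1.1]{AGLR}.

From now on we set $M=\Mloc\otimes_{\calO_E}R$. This is a normal projective model. The proof of Theorem \ref{thmB} uses (b) and (c) only through two consequences, which do not depend on sign conventions:
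\begin{itemize}
\item[(P1)] Every irreducible component of $M_k$ is the closure of the $\calG_k$-orbit of $x^M_\lambda$, for some extremal $\lambda$.
\item[(P2)] For $\lambda\in W\mu$, the point $x^M_\lambda$ depends only on $\bar\lambda$.
\end{itemize}

\section{Line bundles on models}

In this section, all models are over $R$.

\subsection{Lifting and linearizing}

\begin{lemma}\label{lemLift}
Let $N$ be a model and set $Z=(N_k)_{\rm red}$. Then every line bundle on $Z$ has a positive power which extends to $N$.
\end{lemma}

\begin{proof}
Let $\hat N$ be the $p$-adic completion of $N$, with structure sheaf $\calO$, and let $\calI\subset\calO$ be the ideal of $Z$. There is an exact sequence of Zariski sheaves
\[
1\to 1+\calI\to\calO^\times\to\calO_Z^\times\to1.
\]
The quotient $(1+\calI)/(1+p^2\calO)$ has a finite filtration whose graded pieces are killed by $p$. Since $N$ is flat, the logarithm gives $1+p^2\calO\simeq p^2\calO\simeq\calO$.

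By \cite[4.1.5]{EGA}, $H^2(\hat N,\calO)=H^2(N,\calO_N)$. This is a finitely generated $R$-module, and it is torsion because $H^2(X,\calO_X)=0$. Therefore $H^2(\hat N,1+\calI)$ is killed by some $p^r$. So the $p^r$-th power of any line bundle on $Z$ lifts to $\hat N$. The lift is algebraizable by \cite[5.1.4]{EGA}.
\end{proof}

\begin{lemma}\label{lemLin}
Every line bundle $L$ on a normal model $N$ admits an $S$-linearization.
\end{lemma}

\begin{proof}
Since $N$ is normal and $S$ is split, every line bundle on $S\times N$ comes from $N$. So the pull-backs of $L$ by the action and by the projection are isomorphic. Choose an isomorphism which is the identity on $\{1\}\times N$. Its failure to satisfy the cocycle condition is a unit on $S\times S\times N$ which equals $1$ on $S\times\{1\}\times N$ and on $\{1\}\times S\times N$. As $N$ is integral, this unit is the product of a character of $S\times S$ and a unit on $N$. Hence it is $1$.
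\end{proof}

\subsection{Extremal weights}

\begin{lemma}\label{lemWt}
Let $N$ be a normal projective model, $L$ an $S$-linearized nef line bundle on $N$, and $\lambda$ an extremal cocharacter. For every $S$-fixed point $z\in N(k)$, we have
\[
\lan\wt_L(z),\nu_\lambda\ran\leq\lan\wt_L(x_\lambda),\nu_\lambda\ran.
\]
If $L$ is ample, equality holds only for $z=x^N_\lambda$.
\end{lemma}

\begin{proof}
Suppose first that $L$ is ample. After taking a power, we can assume that it is very ample. Choose an $R$-basis $\sigma_0,\dots,\sigma_r$ of $H^0(N,L)$ consisting of $S$-eigenvectors, and set $h=\lan\wt_L(x_\lambda),\nu_\lambda\ran$.

Let $U\subset X_C$ be the open cell centered at $x_\lambda$. It is an affine space whose coordinate functions have negative $\nu_\lambda$-weights. The bundle $L|_U$ is generated by an eigenvector of weight $h$. So all $\nu_\lambda$-weights of $H^0(U,L)$ are at most $h$, and the weight $h$ has multiplicity one. Since $N$ is flat, the $\sigma_i$ remain linearly independent in $H^0(U,L)$. Hence they have weights at most $h$, and at most one of them has weight $h$.

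If $\sigma_i(z)\neq0$, then $\sigma_i$ has weight $\wt_L(z)$. This gives the inequality. If equality holds, then the section of weight $h$ is the only $\sigma_i$ which does not vanish at $z$. This determines $z$. Since equality holds for $x_\lambda^N$, we obtain $z=x^N_\lambda$.

If $L$ is only nef, choose an ample $S$-linearized line bundle $A$, by Lemma \ref{lemLin}. Apply the above to $L^n\otimes A$, divide by $n$, and let $n$ tend to infinity.
\end{proof}

\subsection{Comparing two models}\label{ssComp}
Let $N$ be a normal projective model. Let $\Gamma$ be the normalization of the closure of the diagonal copy of $X$ in $N\times_RM$. It is a projective model, with birational projections
\[
N\xleftarrow{\ u\ }\Gamma\xrightarrow{\ v\ }M.
\]
Since $M$ is normal, $v$ has connected fibers and is an isomorphism over the generic points of $M_k$. For an irreducible component $Y$ of $M_k$, we denote by $\wti Y\subset\Gamma_k$ its strict transform.

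\begin{prop}\label{propComp}
Let $L$ be an ample line bundle on $M$ and $L'$ a nef line bundle on $N$. Suppose that $L$ and $L'$ are isomorphic on the generic fiber, and that $v^*L$ and $u^*L'$ are numerically equivalent on each $\wti Y$. Then $u$ is an isomorphism and $u^*L'\simeq v^*L$.
\end{prop}

\begin{proof}
An isomorphism on the generic fiber gives $u^*L'\simeq (v^*L)(D)$, where $D$ is a Cartier divisor supported on $\Gamma_k$. Since $M_k$ is reduced, $\pi$ vanishes to order one along each $\wti Y$. After multiplying the isomorphism by a power of $\pi$, we can therefore assume that
\begin{equation}\label{eqMax}
\max_Y\ \ord_{\wti Y}(D)=0.
\end{equation}
In particular, $v_*D\leq0$.

We first show that $D\leq0$. Let $A$ be an ample line bundle on $\Gamma$. For large $r$, the sheaf $v_*(A^{-1})\otimes L^r$ has a non-zero section. So $A\simeq(v^*L^r)(-\Delta)$ with $\Delta\geq0$. For every $n\geq1$, the bundle
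\[
A\otimes u^*L'^{\,n}\simeq(v^*L^{r+n})(nD-\Delta)
\]
is ample. Let $P$ be a prime divisor on $\Gamma$. Choose a section $\sigma$ of some $e$-th power of this bundle which generates it at the generic point of $P$. Viewed as a rational section of $v^*L^{e(r+n)}$, it satisfies
\[
\operatorname{div}(\sigma)\geq e(\Delta-nD),
\]
with equality along $P$. Since $v_*(\Delta-nD)\geq0$ and $M$ is normal, $\sigma$ is a regular section of $L^{e(r+n)}$ on $M$. Hence $\ord_P(\Delta-nD)=\ord_P(\sigma)/e\geq0$. This holds for all $n$, so $\ord_P(D)\leq0$.

Next, a fiber of $v$ over a closed point is either contained in $\Supp D$ or disjoint from it. Otherwise, being connected, it would contain an integral curve $\gamma$ which meets $\Supp D$ but does not lie in it. Then $D\cdot\gamma<0$, whereas $D\cdot\gamma=u^*L'\cdot\gamma\geq0$. It follows that $\Supp D=v^{-1}(\Sigma)$ for a closed subset $\Sigma\subset M_k$.

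Now let $Y$ be a component of $M_k$. If $\ord_{\wti Y}(D)<0$, then $Y\subset\Sigma$. If $\ord_{\wti Y}(D)=0$, then $-D$ restricts to an effective Cartier divisor on the projective variety $\wti Y$. By assumption this divisor is numerically trivial, so it is empty. Since $\wti Y\to Y$ is surjective, we get $Y\cap\Sigma=\emptyset$. The second case occurs, by (\ref{eqMax}), and $M_k$ is connected. Hence $\Sigma=\emptyset$ and $D=0$.

Finally, $\Gamma\to N\times_RM$ is finite, so $v^*L$ is ample relative to $u$. It is also the pull-back of $L'$ by $u$. Therefore $u$ is finite. As $u$ is birational and $N$ is normal, $u$ is an isomorphism.
\end{proof}

\section{Proof of the mapping property}

Let $N$ and $f$ be as in Theorem \ref{thmB}, and set $Z=(N_k)_{\rm red}$. We keep the notation of \S\ref{ssComp}. Our goal is to check the assumptions of Proposition \ref{propComp} for a suitable pair of line bundles.

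\subsection{The two line bundles}\label{ssTwo}
For a power $q$ of $p$, let $\varphi_q:M_k\to M_k^{(q)}$ be the relative Frobenius over $k$. It is bijective on points, and $\calG_k$ acts on its target through $\calG_k\to\calG_k^{(q)}$. For large $q$, the map $\varphi_q\circ f$ is the perfection of a $k$-morphism
\[
f_q:Z\longrightarrow M_k^{(q)}.
\]
This morphism is equivariant, as can be checked on $k$-points.

Choose an ample $S$-linearized line bundle $L_0$ on $M$. The Frobenius twist $H$ of $L_0|_{M_k}$ is an ample $S$-linearized line bundle on $M_k^{(q)}$, and $\varphi_q^*H=L_0^q|_{M_k}$. By Lemma \ref{lemLift}, there are $m>0$ and a line bundle $L'$ on $N$ with
\begin{equation}\label{eqL}
L'|_Z\simeq f_q^*H^m.
\end{equation}
Then $L'$ is nef. Set $L=L_0^{qm}$.

Choose an $S$-linearization of $L'$, by Lemma \ref{lemLin}. As $Z$ is proper, connected and reduced, the linearizations on the two sides of (\ref{eqL}) differ by a character of $S$. We twist the linearization of $L'$ so that they agree. Then
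\begin{equation}\label{eqMatch}
\wt_{L'}(z)=\wt_L(f(z))\qquad\text{for every $S$-fixed } z\in N(k).
\end{equation}

\subsection{The extremal points}

\begin{lemma}\label{lemPts}
If $\lambda$ is extremal, then $f(x_\lambda^N)=x_\lambda^M$ and $\wt_{L'}(x_\lambda)=\wt_L(x_\lambda)$.
\end{lemma}

\begin{proof}
Since $f$ is surjective, its fiber over $x^M_\lambda$ is a non-empty closed $S$-stable subset of $Z$. By Borel's theorem it contains a fixed point $z$. Lemma \ref{lemWt} for $(N,L')$ and (\ref{eqMatch}) give
\[
\lan\wt_L(f(x_\lambda^N)),\nu_\lambda\ran
=\lan\wt_{L'}(x_\lambda^N),\nu_\lambda\ran
\geq\lan\wt_{L'}(z),\nu_\lambda\ran
=\lan\wt_L(x_\lambda^M),\nu_\lambda\ran.
\]
Lemma \ref{lemWt} for the ample bundle $L$ on $M$ now forces $f(x_\lambda^N)=x_\lambda^M$. The equality of weights follows from (\ref{eqMatch}).
\end{proof}

\subsection{The irreducible components}

\begin{lemma}\label{lemComp}
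For each irreducible component $Y$ of $M_k$, we have $f_q\circ u=\varphi_q\circ v$ on $\wti Y$. Hence $u^*L'$ and $v^*L$ are isomorphic on $\wti Y$. Moreover, the volumes on the generic fiber satisfy
\begin{equation}\label{eqIneq}
(L'^{\,d})\geq(L^d).
\end{equation}
\end{lemma}

\begin{proof}
By (P1), $Y$ is the closure of the orbit of $x_\lambda^M$ for some extremal $\lambda$. The orbit of $x_\lambda^\Gamma$ maps onto this orbit, so its closure is $\wti Y$. For $g\in\calG(k)$, Lemma \ref{lemPts} gives
\[
f(u(g\,x_\lambda^\Gamma))=g\,f(x_\lambda^N)=g\,x_\lambda^M=v(g\,x_\lambda^\Gamma).
\]
So the two morphisms agree on a dense set of $k$-points of the variety $\wti Y$, and they are equal. The assertion about line bundles follows from (\ref{eqL}).

Set $Y'=u(\wti Y)$. Then $f(Y')=Y$. So $Y'$ has dimension $d$ and is a component of $N_k$, and different $Y$ give different $Y'$. Since $N$ is normal, $u$ is an isomorphism over the generic point of $Y'$. Thus $\wti Y$ is birational to both $Y$ and $Y'$, and
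\[
(L'^{\,d}\cdot Y')=(L^d\cdot Y).
\]
By flatness, $(L'^{\,d})$ is the sum of the degrees of $L'$ on all components of $N_k$, counted with their multiplicities. These degrees are non-negative because $L'$ is nef. Since $M_k$ is reduced, we obtain
\[
(L'^{\,d})\geq\sum_Y(L'^{\,d}\cdot Y')=\sum_Y(L^d\cdot Y)=(L^d).\qedhere
\]
\end{proof}

\subsection{The generic fiber}

\begin{lemma}\label{lemGen}
The line bundles $L$ and $L'$ are isomorphic on $X_K$.
\end{lemma}

\begin{proof}
It is enough to prove this over $C$. Write $L=\boxtimes\,\calO(a_j)$ and $L'=\boxtimes\,\calO(a'_j)$, with $a_j>0$ and $a'_j\geq0$. Let $\chi$ and $\chi'$ be the corresponding weights, as in \S\ref{ssFix}. Fix an $I$-orbit $\mathfrak o$ of nodes of the Dynkin diagram.

By Lemma \ref{lemPts} and (\ref{eqWt}), the restriction of $w(\chi-\chi')$ to $S$ is independent of $w\in W_0$. So $(\chi-\chi')|_S$ is $W_0$-invariant. It also lies in the span of the relative roots, and hence it is zero. Pairing it with $\sum_{i\in\mathfrak o}\alpha_i^\vee\in X_*(S)$ gives
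\begin{equation}\label{eqSum}
\sum_{j\in\mathfrak o\cap J}a'_j=\sum_{j\in\mathfrak o\cap J}a_j.
\end{equation}

Now take $i,j\in\mathfrak o\cap J$. The cocharacters $s_i\mu=\mu-\alpha_i^\vee$ and $s_j\mu=\mu-\alpha_j^\vee$ have the same image in $X_*(T)_I$. By (P2), the points $x_{s_i\mu}$ and $x_{s_j\mu}$ have the same reduction in $M$. So $L$ has the same weight at both. By (\ref{eqWt}), this means that
\[
(\chi-a_i\alpha_i)|_S=(\chi-a_j\alpha_j)|_S.
\]
Since $\alpha_i|_S=\alpha_j|_S\neq0$, we get $a_i=a_j$.

Thus both $a_j$ and $d_j$ are constant on $\mathfrak o\cap J$. By (\ref{eqSum}) and the inequality of arithmetic and geometric means,
\[
\prod_{j\in\mathfrak o\cap J}(a'_j)^{d_j}\leq\prod_{j\in\mathfrak o\cap J}a_j^{d_j},
\]
with equality only if $a'_j=a_j$ for all $j\in\mathfrak o\cap J$. Multiply these inequalities over all $\mathfrak o$ and use (\ref{eqVol}). We find $(L'^{\,d})\leq(L^d)$, with equality only if $a'_j=a_j$ for all $j\in J$. Equality holds by (\ref{eqIneq}).
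\end{proof}

\subsection{End of the proof}
By Lemmas \ref{lemComp} and \ref{lemGen}, Proposition \ref{propComp} applies. So $u$ is an isomorphism, and
\[
\theta=v\circ u^{-1}:N\longrightarrow M
\]
is a morphism of models with $\theta^*L\simeq L'$.

It remains to see that $\theta$ induces $f$. Let $y\in M(k)$. The fiber $\theta^{-1}(y)$ is connected and $L'$ is trivial on it. By (\ref{eqL}) and the ampleness of $H$, the map $f$ is constant on this fiber. If $Y$ is a component of $M_k$ through $y$, the fiber meets $u(\wti Y)$, where $f$ and $\theta$ agree by Lemma \ref{lemComp}. Hence $f$ and $\theta$ agree on all $k$-points, and therefore on $N_k^\pf$. This proves Theorem \ref{thmB}. \qed

\section{Application to uniqueness}

\subsection{The conjecture of He, Pappas and Rapoport}

\begin{cor}\label{corFin}
Let $N$ be a model over $R$, and suppose that there is an equivariant surjection $f:N_k^\pf\to\calA$ with finite fibers. Then the normalization of $N$ is isomorphic to $M$. If $N_k$ is reduced, then $N\simeq M$.
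\end{cor}

\begin{proof}
The hypothesis passes to the normalization, so we can assume that $N$ is normal. The morphism $f_q$ of \S\ref{ssTwo} is now finite, so $f_q^*H$ is ample. By Lemma \ref{lemLift}, a power of it extends to $N$, and the extension is ample by \cite[4.7.1]{EGA}. Hence $N$ is projective.

Theorem \ref{thmB} gives a morphism $N\to M$ which induces $f$. It is proper and birational with finite fibers. As $M$ is normal, it is an isomorphism. The last assertion holds because a model with reduced special fiber is normal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Normalization commutes with the regular base change $\calO_E\to\calO_{\br E}$. So we can assume that $N$ is normal, and Corollary \ref{corFin} gives an isomorphism of models over $\calO_{\br E}$.

Consider the closure of the diagonal copy of $X$ in $N\times_{\calO_E}\Mloc$. Its formation commutes with flat base change. Its two projections become isomorphisms over $\calO_{\br E}$, so they are isomorphisms by faithfully flat descent. The resulting isomorphism $N\simeq\Mloc$ is equivariant, since it is so on the generic fiber.
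\end{proof}

\subsection{Equivariant lifts of the special fiber}
We now drop the assumption on the generic fiber. In this subsection, $K\subset C$ is any finite extension of $\br F$, and $R$ is its ring of integers.

\begin{thm}\label{thmC}
Let $N$ be a flat proper $R$-scheme with an action of $\calG$, such that $N_k$ is equivariantly isomorphic to $\Mloc_k$.
\begin{itemize}
\item[a)] If $G$ splits over $\br F$, then $N$ is equivariantly isomorphic to $\Mloc\otimes R$.
\item[b)] If $G$ is adjoint, there is a unique dominant minuscule cocharacter $\mu'$ such that $K$ contains the reflex field of $\{\mu'\}$ and $N\simeq\Mloc_{\calG,\mu'}\otimes R$ equivariantly. It satisfies $\bar\mu'=\bar\mu$.
\end{itemize}
\end{thm}

\begin{proof}
We first identify $N_K$, for arbitrary $G$. By (P1), after conjugating $B$ by an element of $W_0$, we can assume that the orbit of the reduction of $x_\mu$ is dense in a component of $\Mloc_k$. It does not meet the other components, which are $\calG_k$-stable. So it is open in the reduced scheme $\Mloc_k$, and $\Mloc$ is smooth along it.

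Let $z\in N(k)$ be the point which corresponds to the reduction of $x_\mu$. Then $N$ is smooth at $z$, of relative dimension $d$. The $S$-fixed locus in the smooth part of $N$ is smooth over $R$, by \cite[Proposition A.8.10]{CGP}. So $z$ lifts to an $S$-fixed point $x\in N(R)$. Tangent weights are constant along a fixed section of a smooth scheme. Hence $T_xN_K$ and $T_{x_\mu}X$ have the same $S$-weights, counted with multiplicity.

By semicontinuity of the dimension of stabilizers, the $G$-orbit of $x$ has dimension at least $d$. It lies in the smooth locus of $N_K$, so it is open. If $Q$ is the stabilizer of $x$, then $T_xN_K=\operatorname{Lie}G_K/\operatorname{Lie}Q$, because $K$ has characteristic zero. All weights of $2\rho^\vee$ on this quotient are positive. Therefore $Q$ contains the Borel subgroup opposite to $B$, and the orbit is also closed. Since $N_k$ is connected and reduced, $H^0(N,\calO_N)=R$ and $N_K$ is connected. Thus $N_K=G_K/Q$.

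Let $\mu'\in X_*(T_{\rm ad})$ be the sum of those fundamental coweights whose simple roots occur in $\operatorname{Lie}G_C/\operatorname{Lie}Q_C$. It is fixed by $\Gal(C/K)$. The $T$-weights of the tangent space at $x$ are the roots $\alpha$ with $\lan\alpha,\mu'\ran\geq1$. For a positive relative root $a$, let $\Phi_a$ be the set of absolute roots which restrict to $a$. It is $I$-stable and consists of positive roots. The equality of $S$-weights says that
\begin{equation}\label{eqRoots}
\sum_{\alpha\in\Phi_a}\min(1,\lan\alpha,\mu'\ran)=\sum_{\alpha\in\Phi_a}\lan\alpha,\mu\ran.
\end{equation}

If $a$ is simple, then $\Phi_a$ is an $I$-orbit of simple roots, and we can omit the minimum. The fundamental coweights form a basis of $X_*(T_{\rm ad})$ which is permuted by $I$. So the equations for simple $a$ say that $\mu'$ and $\mu$ have the same image in $X_*(T_{\rm ad})_I$. For any $a$, the character $\sum_{\alpha\in\Phi_a}\alpha$ is $I$-invariant, and therefore has the same value on $\mu$ and on $\mu'$. Comparing with (\ref{eqRoots}) gives $\lan\alpha,\mu'\ran\leq1$ for every positive root $\alpha$. Hence $\mu'$ is minuscule and $N_K\simeq X_{\mu'}\otimes K$.

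In case (a), $I$ acts trivially, so $\mu'$ is the image of $\mu$ and $N$ is a model of $X$. In case (b), $N$ is a model of $X_{\mu'}$, and $\calA_{\calG,\mu'}=\calA_{\calG,\mu}$ by Theorem \ref{thmLM} (b). In both cases we conclude by Corollary \ref{corFin}. The cocharacter $\mu'$ is unique because it is determined by the type of the parabolic subgroup $Q$.
\end{proof}

\subsection{Examples}

\begin{Remark}\label{remEx}
a) Surjectivity is needed in Theorem \ref{thmB}. Take $G=\GL_2$, $\mu=(1,0)$, and $\calG$ the Iwahori group scheme of an edge of the tree. The projective line of either vertex is a model. Its special fiber is equivariantly isomorphic to one of the two components of $\Mloc_k$, but the model does not dominate $\Mloc$.

b) A general model is not determined by its fibers, even if it is smooth. Let $F'/F$ be a ramified quadratic extension. Take $\calG={\rm Res}_{\calO_{F'}/\calO_F}\GL_2$, and let $\mu$ be $(1,0)$ at both embeddings. Over $R=\calO_{\br F'}$, the generic fiber is $\bbP^1\times\bbP^1$. The two orderings of the embeddings give two splitting models $N_1$ and $N_2$, as in \cite{PR}. The $i$-th projection extends to $N_i\to\bbP^1_R$.

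The Galois involution exchanges $N_1$ and $N_2$ and acts trivially on $k$. So their special fibers are equivariantly isomorphic; both are the Hirzebruch surface ${\mathbb F}_2$. If the two models were isomorphic, we would get a surjection $N_1\to\bbP^1_R\times_R\bbP^1_R$. This is impossible, since every morphism ${\mathbb F}_2\to\bbP^1$ factors through the ruling. These models satisfy (P1) but not (P2), which is the property used in Lemma \ref{lemGen}.
\end{Remark}

\end{document}
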